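\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{genusAgain}{Theorem \ref{thm:genus}}
\newtheorem*{univAgain}{Theorem \ref{thm:univ}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Mbar}{\overline{M}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\PGL}{\mathrm{PGL}}
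\newcommand{\supp}{\mathrm{supp}}

\title[Universality for the Mori cone of $\Mbar_{g,n}$]{Harmonic quadruples and universality for the Mori cone of $\Mbar_{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the prediction of Gibney, Keel, and Morrison that the Mori cone of the moduli space of stable curves is generated by rational curves. This prediction is weaker than the F-conjecture, which Alexeev recently disproved. We show that in characteristic zero, curves of genus at most $G$ do not generate the Mori cone of $\Mbar_{0,n}$, even after taking the closure, once $n$ is large in terms of $G$.

We also prove that the Mori cone of any smooth projective surface over $\overline{\QQ}$ is a linear image of a face of the Mori cone of $\Mbar_{g,n}$, for all but finitely many $(g,n)$. In particular, with finitely many exceptions, the nef cone of $\Mbar_{g,n}$ is not semialgebraic.
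\end{abstract}

\maketitle

\section{Introduction}

Let $\Mbar_{g,n}$ be the moduli space of stable $n$-pointed curves of genus $g$ over an algebraically closed field $k$ of characteristic zero. Its \textbf{Mori cone} $\NE(\Mbar_{g,n})$ is the closed convex cone generated by the numerical classes of curves, and its \textbf{nef cone} is the dual cone. The one-dimensional boundary strata are called \textbf{F-curves}.

The F-conjecture, which goes back to Fulton and Faber and was stated in general by Gibney, Keel, and Morrison \cite{GKM}, asserts that the F-curves generate the Mori cone. It holds for $\Mbar_{0,n}$ when $n\leq7$ \cite{KeM} and when $n=8$ \cite{FM}, but it is now known to fail in general.

\begin{theorem}[From {\cite[Corollary 1.2]{Ale1}}]\label{thm:alexeev}
For all sufficiently large $n$, the F-curves do not generate $\NE(\Mbar_{0,n})$.
\end{theorem}

Small counterexamples in positive characteristic are given in \cite{Ale2}. On the side of divisors, it was known earlier that for large $n$ the space $\Mbar_{0,n}$ is not a Mori dream space \cite{CT} and has a non-polyhedral effective cone \cite{CLTU}. Those results pass through other birational models of $\Mbar_{0,n}$, and do not describe its own Mori cone.

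As emphasized in \cite{GKM}, the F-conjecture contains the qualitative predictions that the Mori cone is polyhedral and that it is generated by rational curves. The counterexamples in \cite{Ale1} are themselves rational curves. So Theorem \ref{thm:alexeev} leaves open whether the conjecture can be repaired by allowing more rational curves, and whether the cone has some other finite description. Our first main result rules out the first possibility.

\begin{theorem}\label{thm:genus}
Let $G\geq0$. For all sufficiently large $n$, the closed convex cone generated by the curves of geometric genus at most $G$ is a proper subcone of $\NE(\Mbar_{0,n})$.
\end{theorem}

Our second main result is a universality theorem, in the spirit of those of Mn\"ev \cite{Mnev} and Vakil \cite{Vakil}.

\begin{theorem}\label{thm:univ}
Let $X$ be a smooth projective surface over $\overline{\QQ}$. For all but finitely many pairs $(g,n)$, there is a face of $\NE(\Mbar_{g,n})$ and a linear map that sends this face onto $\NE(X)$.
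\end{theorem}

This includes the unpointed spaces $\Mbar_g$ of large genus. It follows that no finite list of inequalities, linear or polynomial, describes the nef cone.

\begin{corollary}\label{cor:semialg}
For all but finitely many $(g,n)$, neither the Mori cone nor the nef cone of $\Mbar_{g,n}$ is semialgebraic, and the Mori cone has uncountably many extremal rays.
\end{corollary}

Our proofs use Theorem \ref{thm:alexeev} once, to obtain an extremal ray that is not spanned by an F-curve. We know nothing else about this ray, not even whether it contains a curve. We insert new marked points so as to glue copies of it along sets of four labels, and consider the face of classes that project into the ray on every copy. Such a face behaves like a linkage whose parts cannot collapse while they move. With these linkages we first force parallelograms, then harmonic quadruples, and finally arbitrary polynomial equations. The argument uses compactness and gives no explicit bound on $g$ or $n$.

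Section \ref{sec:background} collects the facts we need about cones, moduli spaces, and the projective line. Section \ref{sec:prelim} describes extremal rays in terms of point configurations. The linkages are built in Section \ref{sec:main}. We prove Theorem \ref{thm:genus} and the genus zero case of Theorem \ref{thm:univ} in Section \ref{sec:apps}, and pass to positive genus in Section \ref{sec:positive}.

\section{Background}\label{sec:background}

\subsection{Cones and faces}

Let $C$ be a closed convex cone, containing no line, in a finite-dimensional real vector space. A \textbf{face} of $C$ is a convex subcone $\cF$ such that $\gamma,\gamma'\in C$ and $\gamma+\gamma'\in\cF$ imply $\gamma,\gamma'\in\cF$. A nonzero element is \textbf{extremal} if the ray through it is a face.

A face is the intersection of $C$ with a linear subspace, and each of its elements is a sum of extremal elements lying in it. Intersections of faces are faces. If a linear map sends $C'$ into $C$, then the preimage in $C'$ of a face is a face. If $C$ is the closed convex cone generated by some set, then every extremal element is a limit of positive multiples of elements of that set.

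\begin{definition}
A \textbf{shadow} of $C$ is the image of a face of $C$ under a linear map.
\end{definition}

By taking preimages, we see that a shadow of a shadow of $C$ is a shadow of $C$. If $Y\to Y'$ is a surjection of projective varieties, then $\NE(Y')$ is the image of $\NE(Y)$, so it is a shadow.

\subsection{The moduli space $\Mbar_{0,S}$}\label{sec:moduli}

For a finite set $S$ of \textbf{labels}, write $N(S)=\NE(\Mbar_{0,S})$, with $N(S)=0$ if $|S|\leq3$. For $P\subseteq S$ and $\gamma\in N(S)$, write $\gamma|_P\in N(P)$ for the pushforward under the forgetful map. A \textbf{quadruple} is a four-element subset $Q\subseteq S$. Since $\Mbar_{0,Q}\cong\PP^1$, the class $\gamma|_Q$ has a degree $d_Q(\gamma)\geq0$. We set
$$\|\gamma\|=\sum_Q d_Q(\gamma).$$

Each closed boundary stratum is a product of smaller spaces $\Mbar_{0,m}$, one for each vertex of its dual tree, and the boundary divisors $\Delta_I$ generate the Picard group \cite{Keel}. Let $f$ be a real function on subsets of $S$ with $f(\emptyset)=0$ and $f(I)=f(S\setminus I)$. Following \cite{Fed}, put
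$$D_f=\sum_{s\in S}f(\{s\})\,\psi_s-\sum f(I)\,\Delta_I,$$
where each boundary divisor occurs once in the second sum. Every real divisor class has this form. The class $\kappa=\sum\psi_s-\sum\Delta_I$ is ample. We will use two standard pullback rules in Section \ref{sec:positive}. The pullback of $D_f$ under a forgetful map is given by the function $I\mapsto f(I\cap S)$. If $q:S\to W$ is surjective, and $\Mbar_{0,W}\to\Mbar_{0,S}$ attaches fixed tails carrying the fibers of $q$, then the pullback of $D_f$ is given by $J\mapsto f(q^{-1}(J))$.

\subsection{Harmonic quadruples and places}

Let $L$ be a field of characteristic zero. We call elements of $\PGL_2(L)$ \textbf{M\"obius maps}. Each double transposition of four distinct points of $\PP^1(L)$ is induced by a unique M\"obius map.

\begin{definition}
An ordered quadruple $(z_1,z_2;z_3,z_4)$ in $\PP^1(L)$ is \textbf{harmonic} if some M\"obius map sends it to $(0,\infty;1,-1)$.
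\end{definition}

The entries of a harmonic quadruple are distinct. It stays harmonic when we swap the two pairs, or swap the entries of one pair.

\begin{example}\label{ex:harmonic}
The quadruples
$$\left(y,z;\infty,\tfrac{y+z}2\right),\qquad (z,\infty;y,2z-y),\qquad\left(1,-1;z,\tfrac1z\right)$$
are harmonic whenever their first three entries are distinct.
\end{example}

We also recall the classical \emph{complete quadrangle theorem}. Let $p_1,\dots,p_4$ be points of a projective plane over $L$, no three collinear. Set $o=p_1p_2\cap p_3p_4$, $q_1=p_1p_3\cap p_2p_4$, and $q_2=p_1p_4\cap p_2p_3$. Then $q_1\neq q_2$, the line $q_1q_2$ meets $p_1p_2$ in a single point $q_3$, and $(p_1,p_2;o,q_3)$ is harmonic.

A \textbf{place} from a field $K$ to $L$ is a map $\varphi:\PP^1(K)\to\PP^1(L)$ of the following form. There is a valuation ring $\cV$ of $K$, possibly $K$ itself, such that $\varphi$ is a ring homomorphism on $\cV$ whose kernel is the maximal ideal, and $\varphi=\infty$ outside $\cV$. If $L$ is algebraically closed, then every homomorphism from a subring of $K$ to $L$ extends to a place.

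\section{Preliminaries on extremal rays}\label{sec:prelim}

\subsection{Configurations}

Let $\Omega$ be an algebraic closure of $k(t)$. A point $\xi\in Y(\Omega)$ of a projective $k$-variety $Y$ is given by a morphism $B\to Y$ from a smooth projective curve with $k(t)\subseteq k(B)\subseteq\Omega$. We put
$$[\xi]=\frac{\xi_*[B]}{[k(B):k(t)]}\in\NE(Y).$$
If $Y$ is a projective space, the degree of $[\xi]$ is the \textbf{height} $h(\xi)$. On $\Omega\subset\PP^1(\Omega)$ the height vanishes exactly on $k$. Counting poles gives $h(1/u)=h(u)$ and $h(u\pm v),h(uv)\leq h(u)+h(v)$. It also shows that the height of a root of a monic polynomial is at most the sum of the heights of the coefficients.

\begin{definition}
A \textbf{configuration} on $S$ is a map $x:S\to\PP^1(\Omega)$, not necessarily injective. We write $h(x)=\max_s h(x(s))$. If $x$ takes at least three values, attach at each repeated value a tail, defined over $k$, that carries the corresponding labels. This gives a point of $\Mbar_{0,S}(\Omega)$, whose class we denote by $[x]\in N(S)$. If $x$ takes at most two values, we set $[x]=0$.
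\end{definition}

The class $[x]$ does not depend on the tails and is unchanged by M\"obius maps. We have $[x]|_P=[x|_P]$. The degree $d_Q([x])$ is the height of the cross-ratio of $x(Q)$ if $x$ is injective on $Q$, and is zero otherwise.

\begin{example}\label{ex:F}
If $x$ takes exactly four values, then $[x]$ is a multiple of the class of an F-curve, which depends only on the partition of $S$ into the fibers of $x$.
\end{example}

\begin{lemma}\label{lem:generate}
Let $B\subseteq\Mbar_{0,S}$ be an irreducible curve, and embed $k(B)$ in $\Omega$ over $k$. Then $[B]$ is a nonnegative combination of classes of configurations with values in $\PP^1(k(B))$. Moreover, $\|\cdot\|$ is the degree with respect to an ample class.
\end{lemma}

\begin{proof}
The smallest closed stratum containing $B$ is a product, and $N_1$ of this product is the direct sum of the spaces $N_1$ of its factors. The component of $[B]$ in a factor is a multiple of the class of the configuration obtained by contracting the generic curve onto the corresponding irreducible component. This proves the first claim.

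A configuration with $\|[x]\|=0$ is M\"obius equivalent to one with values in $\PP^1(k)$, so $[x]=0$. By the first claim, the map $\Mbar_{0,S}\to\prod_Q\Mbar_{0,Q}$ contracts no curve. It is therefore finite.
\end{proof}

Let $T\subset S$ have at least three elements, and let $\infty\in S\setminus T$ be a distinguished label. We write $\psi_T(\gamma)=\psi_\infty\cdot\gamma|_{T\cup\{\infty\}}$. The next lemma is Kapranov's description of the morphism $|\psi_\infty|$ \cite{Kap}; see also \cite[Lemma 3.3]{Ale1}.

\begin{lemma}\label{lem:psi}
Let $x$ be a configuration with $x(\infty)=\infty$, and fix $y_0\in T$. If $x$ is constant on $T$ or takes the value $\infty$ on $T$, then $\psi_T([x])=0$. Otherwise $\psi_T([x])$ is the height of the point with homogeneous coordinates $x(y)-x(y_0)$ for $y\in T\setminus\{y_0\}$.
\end{lemma}

\subsection{Realizations}

An extremal class $\gamma\in N(S)$ need not be a multiple of the class of a curve. However, Lemma \ref{lem:generate} gives configurations $x_j$ and real numbers $\lambda_j>0$ with $\lambda_j[x_j]\to\gamma$. We say that $(x_j)$ \textbf{approximates} $\gamma$. We package such a sequence as a single configuration over a larger field.

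\begin{definition}
Let $(x_j)$ approximate $\gamma$, and let $\cU$ be a nonprincipal ultrafilter on the indices. Let $L$ be the ultrapower of $\Omega$, and let $L_0\subseteq L$ consist of the sequences $(u_j)$ with $\lim_{\cU}\lambda_jh(u_j)=0$. The map
$$\iota:S\to\PP^1(L),\qquad \iota(s)=(x_j(s))_j,$$
is a \textbf{realization} of $\gamma$, and so is its composition with any M\"obius map.
\end{definition}

The height inequalities show that $L_0$ is an algebraically closed subfield of $L$. By \L o\'s's theorem, a finite Boolean combination of polynomial equations over $\QQ$ holds for the values $(x_j(s))_j$ if and only if it holds for $x_j$ for all $j$ in some member of $\cU$.

A \textbf{circle} is the image of $\PP^1(L_0)$ under a M\"obius map. Three distinct points lie on a unique circle. We call a quadruple $Q$ \textbf{moving} for $\gamma$ if $d_Q(\gamma)>0$. Since $d_Q(\gamma)=\lim\lambda_jd_Q([x_j])$, we have
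\begin{equation}\label{eq:moving}
Q\text{ is moving}\iff\iota(Q)\text{ is not contained in a circle.}
\end{equation}
Thus a set of labels contains no moving quadruple exactly when its image lies on a circle. The circles through $\infty$ are the affine $L_0$-lines in $L$, with $\infty$ added.

\begin{lemma}\label{lem:seed}
There is an extremal class $\gamma_0\in N(S_0)$, for some $S_0$, and five labels $\infty,a,b,c,d\in S_0$, such that each quadruple among these five that contains $\infty$ is moving.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:alexeev}, some extremal class $\gamma_0$ is not a multiple of the class of an F-curve. Let $\iota$ be a realization. It takes at least five values, since otherwise infinitely many $x_j$ would take at most four values, and Example \ref{ex:F} would apply to the limit. As $\|\gamma_0\|>0$, there is a moving quadruple. Extend it to five labels with distinct values.

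Any two quadruples among these five share three labels. If both lay on circles, then all five values would lie on one circle. So at most one quadruple is not moving. If there is one, let $\infty$ be the label it omits, and otherwise choose $\infty$ arbitrarily.
\end{proof}

\subsection{Gadgets}

\begin{definition}
A \textbf{gadget} on a finite set $P$ is a finite set $S\supseteq P$ together with a face $\cF$ of $N(S)$. A set $\cX$ of configurations on $P$ \textbf{lifts} to the gadget if there is a constant $c$ with the following property. Every $x\in\cX$ has a sequence of extensions $x_j:S\to\PP^1(\Omega)$ such that $h(x_j)\leq c\,h(x)$ and all limit points of $[x_j]$ lie in $\cF$.
\end{definition}

\begin{example}\label{ex:constant}
On a quadruple $Q$, the face $\{0\}\subset N(Q)$ is a gadget. All configurations with constant cross-ratio lift to it. For F-curves, this is the constraint behind the line and quartet rules of \cite[Corollary 3.6]{Ale1}.
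\end{example}

Suppose we have finitely many gadgets $(S_\alpha,\cF_\alpha)$ on subsets $P_\alpha\subseteq P$. To \textbf{glue} them, let $S$ be the disjoint union of $P$ and the sets $S_\alpha\setminus P_\alpha$, and take the face
$$\cF=\{\gamma\in N(S):\gamma|_{S_\alpha}\in\cF_\alpha\text{ for all }\alpha\}.$$

\begin{lemma}\label{lem:glue}
Let $\cX$ be a set of configurations on $P$ whose restrictions to each $P_\alpha$ lift to $(S_\alpha,\cF_\alpha)$. There is a constant $c$ such that for every $x\in\cX$, some $\gamma\in\cF$ satisfies $\gamma|_P=[x]$ and $\|\gamma\|\leq c\,h(x)$.
\end{lemma}

\begin{proof}
The $j$th extensions to the sets $S_\alpha$ combine into an extension $x_j$ to $S$. Its height, and hence $\|[x_j]\|$, is at most a fixed multiple of $h(x)$. Take $\gamma$ to be a limit point of $[x_j]$.
\end{proof}

The next lemma lets us attach a copy of an extremal class to any four points with nonconstant cross-ratio.

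\begin{lemma}\label{lem:attach}
Let $(x_j)$ approximate an extremal class $\gamma\in N(S)$, and let $Q$ be moving. Then the configurations $y$ on $Q$ with $[y]\neq0$ lift to $(S,\RR_{\geq0}\gamma)$. The extensions can be obtained from the $x_j$ by applying automorphisms of $\Omega$ over $k$ and M\"obius maps.
\end{lemma}

\begin{proof}
After discarding finitely many terms, we have $0<\|[x_j]\|\leq c\,d_Q([x_j])$ for a fixed $c$. The cross-ratios of $x_j(Q)$ and $y(Q)$ lie outside $k$, so an automorphism of $\Omega$ over $k$ takes the first to the second. Applying it only changes the embedding of a function field into $\Omega$, so it multiplies $[x_j]$ by a positive number. After a M\"obius map we obtain an extension $x_j'$ of $y$.

The classes $[x_j']$ have fixed degree on $Q$, so they converge to a multiple of $\gamma$. Each value of $x_j'$ is either a value of $y$, or is given by a fixed rational formula in three values of $y$ and a cross-ratio of height at most $c\,d_Q([y])$. This gives the height bound.
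\end{proof}

\section{The main construction}\label{sec:main}

We build two gadgets. The first is made of five copies of the class in Lemma \ref{lem:seed}. The second is an extremal ray in a face glued from many copies of the first. We then glue copies of the second to obtain the face used in our main theorems.

\subsection{The parallelogram gadget}

\begin{proposition}\label{prop:parallelogram}
There is a gadget $(S,\cF)$ on five labels $\{\infty,a,b,c,e\}$ with the following properties.
\begin{enumerate}[(1)]
\item Every $\gamma\in\cF$ satisfies $d_{\{\infty,a,b,c\}}(\gamma)=d_{\{\infty,a,e,c\}}(\gamma)$.
\item The configurations $y$ for which $y(\infty)=\infty$, the values $y(a),y(b),y(c)\in\Omega$ are affinely independent over $k$, and $y(e)=y(a)+y(c)-y(b)$ lift to the gadget.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\gamma_0\in N(S_0)$ and $\infty,a,b,c,d$ as in Lemma \ref{lem:seed}. Consider the permutations
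$$\tau_1=(\infty\ a)(b\ c),\quad\tau_2=(\infty\ b)(a\ d),\quad\tau_3=(\infty\ b)(c\ d),\quad\tau_4=(\infty\ c)(a\ b).$$
The support $Q_i$ of $\tau_i$ is moving for $\gamma_0$. Let $S^0,\dots,S^4$ be copies of $S_0$, and write $s^i$ for the copy of $s$ in $S^i$. Form $S$ by identifying $s^i$ with $\tau_i(s)^{i-1}$ for all $s\in Q_i$ and $1\leq i\leq4$. Each $S^i$ embeds in $S$, and in $S$ we have
\begin{equation}\label{eq:chain}
\begin{aligned}
\infty^4&=c^3=d^2=a^1=\infty^0,\\
a^4&=b^3=\infty^2=b^1=c^0,\\
c^4&=\infty^3=b^2=\infty^1=a^0.
\end{aligned}
\end{equation}
The label $b^4=a^3$ does not lie in $S^0$. We identify $\infty,a,b,c$ with their copies in $S^0$, and put $e=b^4$.

Let $\cF$ be the face of classes whose pushforward to each $S^i$ is a multiple $r_i\gamma_0$. Computing the degree on the quadruple shared by $S^{i-1}$ and $S^i$ gives $r_{i-1}d_{Q_i}(\gamma_0)=r_id_{Q_i}(\gamma_0)$. Hence $r_0=r_4$. By \eqref{eq:chain}, the set $\{\infty,a,e,c\}$ is the copy of $\{\infty,a,b,c\}$ in $S^4$, which proves (1).

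For (2), use Lemma \ref{lem:attach} to extend $y$ from $\{\infty,a,b,c\}$ to configurations $x_j$ on $S_0$. We may assume that each $x_j$ is injective on each $Q_i$. Let $\mu_i$ be the M\"obius map with $\mu_i\circ x_j=x_j\circ\tau_i$ on $Q_i$, and assign to $s^i$ the value $\mu_1\cdots\mu_i(x_j(s))$. This respects the identifications. It gives the class $[x_j]$ on every $S^i$, and its height is at most a fixed multiple of $h(x_j)$.

By \eqref{eq:chain}, the map $\mu_1\mu_2\mu_3\mu_4$ fixes $\infty$ and exchanges $y(a)$ and $y(c)$. So it is $z\mapsto y(a)+y(c)-z$, and the value assigned to $e$ is $y(e)$.
\end{proof}

\subsection{The harmonic gadget}

Let $\zeta\in k$ be a primitive $20$th root of unity, and put
$$O=\ZZ[\zeta],\qquad M=O+Ot\subset\Omega.$$
The orders of $\zeta,\zeta^2,\zeta^3$ are not prime powers. So $1-\zeta$, $1-\zeta^2$, and $1-\zeta^3$ are units of $O$, and so are $1+\zeta$ and $1+\zeta+\zeta^2$. We view $M$ as a subset of the affine plane $k+kt$. The cosets of $O$ are its \textbf{rows}, and the cosets of $Ot$ are its \textbf{columns}. Let
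$$T_0=\{0\}\cup\{\zeta^i,\ \zeta^it:0\leq i<20\}.$$

Suppose that $L_0\subseteq L$ are fields of characteristic zero, and $\iota$ maps a subset of $M$ to $L\cup\{\infty\}$. We call a triple of points \textbf{proper} if its three values are finite and affinely independent over $L_0$. For a realization with $\iota(\infty)=\infty$, equation \eqref{eq:moving} says that $(a,b,c)$ is proper exactly when $\{\infty,a,b,c\}$ is moving.

\begin{lemma}\label{lem:lattice}
Suppose $\iota:M\to L\cup\{\infty\}$ satisfies the following conditions.
\begin{enumerate}[(i)]
\item No collinear triple is proper.
\item If $(a,b,c)$ is proper, then so is $(a,a+c-b,c)$.
\item The values on $T_0$ are finite, and $T_0$ contains a proper triple.
\end{enumerate}
Then all values of $\iota$ are finite, and $(z,z+\alpha,z+\beta t)$ is proper for all $z\in M$ and all units $\alpha,\beta\in O$.
\end{lemma}

\begin{proof}
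By (i), the finite values on any line in $M$ lie on an $L_0$-line. Say that $v\in M$ is \emph{seen at} $z$ if $\iota(z)$ and $\iota(z+v)$ are finite and distinct. In that case let $\ell(z,v)$ be the $L_0$-line through them. Call $v$ \emph{visible} if it is seen somewhere, in which case $-v$ is visible too. Applying (ii) to $(z+v,z,w)$ gives the following rule.
\begin{equation}\label{eq:seen}
\text{If $v$ is seen at $z$, and $\iota(w)$ is finite and not on $\ell(z,v)$, then $v$ is seen at $w$.}
\end{equation}

Call $z$ \emph{regular} if $(z,z+u,z+s)$ is proper for some $u\in O$ and $s\in Ot$. We claim that if $z$ is regular and $v\in O$ is visible, then $v$ is seen at $z$ and $z+v$ is regular.

By (ii), the triple $(z,z+s-u,z+s)$ is proper. So the line $\ell$ through $\iota(z+s-u)$ and $\iota(z+s)$ misses $\iota(z)$. Suppose $v$ is seen at $y$. If $\ell(y,v)\neq\ell$, then \eqref{eq:seen} shows that $v$ is seen at $z+s-u$ or at $z+s$, and we replace $y$ by that point. These two points share a row, so in all cases we now have $\ell(y,v)=\ell$. By \eqref{eq:seen}, $v$ is seen at $z$. Since $\ell(z,v)=\ell(z,u)$, the triple $(z,z+v,z+s)$ is proper. Two uses of (ii) show that $(z+v,z+v+s,z+s)$ and then $(z+v,z+2v,z+v+s)$ are proper. This proves the claim. The same argument applies to visible $v\in Ot$.

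By (i) and (iii), there is a proper triple $(0,u,s)$ with $u\in T_0\cap O$ and $s\in T_0\cap Ot$. For each $i$, either $\zeta^i$ is seen at $0$, or $\iota(\zeta^i)=\iota(0)$ and $\zeta^i-u$ is seen at $u$. Thus the group $O$ is generated by visible elements, and the same holds for $Ot$. By the claim, every point of $M$ is regular, so every value is finite. Also, each element of $O\cup Ot$ is seen either everywhere or nowhere.

It remains to show that a unit $\alpha\in O$ is visible, since the argument for $\beta t$ is symmetric. Suppose not, and put $\lambda=u/\alpha\in O$. The points $0$, $s+\alpha$, and $\lambda(s+\alpha)=\lambda s+u$ are collinear, and $\iota(s+\alpha)=\iota(s)$. So $\iota(\lambda s+u)$ lies on $\ell(0,s)$, which is the line spanned by the values on the column of $\lambda s$. It also lies on the line spanned by the values on the row of $\lambda s$. As $\lambda s$ is regular, these lines meet only at $\iota(\lambda s)$. Thus $u$ is not seen at $\lambda s$, a contradiction.
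\end{proof}

We chose $O$ so that $M$ contains a complete quadrangle whose vertices are kept apart by Lemma \ref{lem:lattice}, together with all of the associated intersection points.

\begin{example}\label{ex:figure}
Let $E\subset M$ consist of $0,1,\zeta,t,\zeta^2t$ and
$$q_1=1+\zeta-\zeta t,\qquad q_2=\frac{\zeta+\zeta^2+\zeta^2t}{1+\zeta+\zeta^2},\qquad q_3=\frac{2\zeta}{1+\zeta}.$$
The following triples are collinear:
\begin{gather*}
\{0,1,\zeta\},\quad\{0,t,\zeta^2t\},\quad\{q_1,1,t\},\quad\{q_1,\zeta,\zeta^2t\},\\
\{q_2,1,\zeta^2t\},\quad\{q_2,\zeta,t\},\quad\{q_3,1,\zeta\},\quad\{q_3,q_1,q_2\}.
\end{gather*}
\end{example}

\begin{definition}
A map $\iota:E\to L\cup\{\infty\}$ is \textbf{nondegenerate} if none of these eight triples is proper, all four triples in $\{1,\zeta,t,\zeta^2t\}$ are proper, and every point of $E$ lies in a proper triple in $E$.
\end{definition}

For a nondegenerate map, all values are finite. The line through $\iota(1),\iota(\zeta)$ and the line through $\iota(t),\iota(\zeta^2t)$ meet at $\iota(0)$, so these points lie in a plane over $L_0$. The complete quadrangle theorem then shows that
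\begin{equation}\label{eq:harm}
(\iota(1),\iota(\zeta);\iota(0),\iota(q_3))\text{ is harmonic.}
\end{equation}

\begin{lemma}\label{lem:star}
There is a finite set $S^*\supset E\cup\{\infty\}$ and an extremal class $\gamma^*\in N(S^*)$ whose realizations, normalized by $\iota(\infty)=\infty$, are nondegenerate on $E$.
\end{lemma}

\begin{proof}
Any map as in Lemma \ref{lem:lattice} is nondegenerate on $E$. Indeed, all values are finite, the points $0,1,\zeta$ have distinct values on one line, and the points $0,t,\zeta^2t$ have distinct values on a different line.

Nondegeneracy, and each instance of (i), (ii), and (iii), is a first-order statement about the pair $L_0\subseteq L$ and finitely many values. By the compactness theorem, finitely many instances imply nondegeneracy. Choose a finite set $P\subset M$ that contains $E$, $T_0$, and all points occurring in these instances.

We glue gadgets on $P\cup\{\infty\}$. For each collinear triple in $P$, use Example \ref{ex:constant} on that triple together with $\infty$. For each noncollinear ordered triple $(a,b,c)$ in $P$ with $e=a+c-b\in P$, use Proposition \ref{prop:parallelogram}. Call the result $(S^*,\cF)$. The inclusion $P\cup\{\infty\}\to\PP^1(\Omega)$ is a configuration that lifts to each of these gadgets, and it has $\psi_{T_0}=1$ by Lemma \ref{lem:psi}. By Lemma \ref{lem:glue}, some class in $\cF$ has $\psi_{T_0}>0$. Hence some extremal class $\gamma^*\in\cF$ has $\psi_{T_0}(\gamma^*)>0$.

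Let $(x_j)$ approximate $\gamma^*$, and let $\iota$ be an associated realization with $\iota(\infty)=\infty$. The gadgets give (i) and (ii) on $P$. For large $j$ we have $\psi_{T_0}([x_j])>0$, so by Lemma \ref{lem:psi} no label in $T_0$ has the same value as $\infty$. The height of a projective point is at most the sum of the heights of its affine coordinates, so
$$\psi_{T_0}([x_j])\leq\sum_{\{a,b,c\}\subset T_0}d_{\{\infty,a,b,c\}}([x_j]).$$
In the limit, one of these quadruples is moving. So (iii) holds, and $\iota$ is nondegenerate on $E$.
\end{proof}

\begin{proposition}\label{prop:harmonic}
There is a gadget $(S^*,\cF^*)$ on five labels $\{z_1,z_2,z_3,z_4,w\}$ with the following properties.
\begin{enumerate}[(1)]
\item Let $S\supseteq S^*$, and let $\gamma\in N(S)$ be extremal with $\gamma|_{S^*}\in\cF^*$. Then $\{z_1,z_2,z_3,z_4\}$ is not moving. If $\{z_1,z_2,z_3,w\}$ is moving, then every realization of $\gamma$ sends $(z_1,z_2;z_3,z_4)$ to a harmonic quadruple.
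\item The configurations that either send $(z_1,z_2;z_3,z_4)$ to a harmonic quadruple, or take at most two values on these four labels, lift to the gadget.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\cF^*=\RR_{\geq0}\gamma^*$ and $(z_1,z_2,z_3,z_4,w)=(1,\zeta,0,q_3,t)$. In a realization of $\gamma^*$, the labels $z_i$ have distinct values on an $L_0$-line that misses $\iota(w)$. So $\{z_1,z_2,z_3,z_4\}$ is not moving for $\gamma^*$, while $\{z_1,z_2,z_3,w\}$ is. This gives the first assertion of (1).

If $\{z_1,z_2,z_3,w\}$ is moving for $\gamma$, then $\gamma|_{S^*}$ is a positive multiple of $\gamma^*$, and so has the same moving quadruples. Nondegeneracy depends only on which quadruples are moving. So \eqref{eq:harm} applies to realizations of $\gamma$.

Let $y$ be as in (2). If $[y]=0$, give every new label the value $y(z_1)$. The extension has class zero. Otherwise $y$ sends $(z_1,z_2;z_3,z_4)$ to a harmonic quadruple, and has nonconstant cross-ratio on $\{z_1,z_2,z_3,w\}$. By \eqref{eq:harm} and \L o\'s's theorem, $\gamma^*$ is approximated by configurations that send $(z_1,z_2;z_3,z_4)$ to a harmonic quadruple. Apply Lemma \ref{lem:attach} to this sequence and the quadruple $\{z_1,z_2,z_3,w\}$. Field automorphisms and M\"obius maps preserve harmonic quadruples, so the resulting extensions also agree with $y$ at $z_4$.
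\end{proof}

\subsection{Constructing the full face}

Fix a finitely generated field $K$ over $\QQ$.

\begin{definition}
A map $\iota$ from a subset $P\subseteq\PP^1(K)$ to $\PP^1(L)$ is \textbf{harmonic} if it sends a harmonic quadruple $(z_1,z_2;z_3,z_4)$ in $P$ to a harmonic quadruple whenever $\iota(z_1),\iota(z_2),\iota(z_3)$ are distinct. A \textbf{reduction} is a map $\mu\circ\varphi\circ\nu:\PP^1(K)\to\PP^1(\Omega)$, where $\varphi$ is a place from $K$ to $\Omega$, $\nu\in\PGL_2(K)$, and $\mu\in\PGL_2(\Omega)$.
\end{definition}

Reductions are harmonic. Indeed, if $z_1,z_2,z_3$ have distinct images under a place with valuation ring $\cV$, then an element of $\PGL_2(\cV)$ moves them to $0,\infty,1$, and it moves $z_4$ to $-1$. The converse is a version for places of von Staudt's theorem on harmonic maps. We follow the classical argument, using Hua's identity \cite{Hua} to recover squares.

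\begin{lemma}\label{lem:staudt}
If $L$ has characteristic zero, then a harmonic map $\iota:\PP^1(K)\to\PP^1(L)$ that fixes $0,1,\infty$ is a place.
\end{lemma}

\begin{proof}
Let $\cV=\iota^{-1}(L)$. If $y,z\in\cV$ have distinct values, then Example \ref{ex:harmonic} gives
$$\iota\left(\tfrac{y+z}2\right)=\tfrac{\iota(y)+\iota(z)}2,\qquad\iota(2z-y)=2\iota(z)-\iota(y).$$
The second rule shows that $\iota$ fixes every integer. For arbitrary $y,z\in\cV$, consider the identities
$$y+z=\frac{(2y-m)+(2z+m)}2,\qquad -z=\bigl(2\cdot0-(z+m)\bigr)+m,\qquad\frac z2=\frac{(z+m)+(-m)}2.$$
For all but finitely many integers $m$, the two rules are applied here only to points with distinct values. Taking the identities in order, we find that $\cV$ is closed under sums, negatives, and halving, and that $\iota$ respects these operations.

The third quadruple in Example \ref{ex:harmonic} gives
\begin{equation}\label{eq:inverse}
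\iota(1/z)=1/\iota(z)\qquad\text{whenever }\iota(z)\neq\pm1,
\end{equation}
including when $\iota(z)$ is $0$ or $\infty$. From $z-z^2=\bigl(z^{-1}+(1-z)^{-1}\bigr)^{-1}$, we get $\iota(z^2)=\iota(z)^2$ whenever $\iota(z)$ lies outside a fixed finite set. Applying this to $z+m$ for a suitable integer $m$ proves it for all $z\in\cV$. Since $yz=\frac12\bigl((y+z)^2-y^2-z^2\bigr)$, the set $\cV$ is a ring and $\iota$ is a homomorphism on it. Finally, if $z\notin\cV$, then \eqref{eq:inverse} gives $\iota(1/z)=0$. So $\cV$ is a valuation ring, and the kernel is its maximal ideal.
\end{proof}

\begin{lemma}\label{lem:finite}
For every finite $P_0\subset\PP^1(K)$ there is a finite $P\supseteq P_0$ in $\PP^1(K)$ with the following property. Every harmonic map $P\to\PP^1(\Omega)$ that takes at least three values on $P_0$ agrees on $P_0$ with a reduction.
\end{lemma}

\begin{proof}
It suffices to treat maps that are injective on a given triple in $P_0$, and then take the union of the resulting sets $P$. After M\"obius maps of the source and target, the triple is $0,1,\infty$ and is fixed pointwise.

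Let $Z\subseteq(\PP^1_\QQ)^{P_0}$ be the Zariski closure of the $K$-point $(p)_{p\in P_0}$. By Lemma \ref{lem:staudt}, every harmonic map $\iota:\PP^1(K)\to\PP^1(L)$ fixing $0,1,\infty$ satisfies $(\iota(p))_{p\in P_0}\in Z(L)$. By the compactness theorem, the conditions coming from finitely many harmonic quadruples already imply this conclusion. Let $P$ contain those quadruples. A point of $Z(\Omega)$ is a homomorphism from a local ring of $Z$ to $\Omega$. This ring lies in $K$, so the homomorphism extends to a place with the required values.
\end{proof}

\begin{theorem}\label{thm:face}
Let $P_0\subset\PP^1(K)$ be finite. There are finite sets $P_0\subseteq P\subseteq S$ with $P\subset\PP^1(K)$, a face $\cF$ of $N(S)$, and a constant $c$, with the following properties.
\begin{enumerate}[(1)]
\item For every reduction $x$, some $\gamma\in\cF$ satisfies $\gamma|_P=[x|_P]$ and $\|\gamma\|\leq c\,h(x|_P)$.
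\item Let $\gamma\in\cF$ be extremal with $\gamma|_{P_0}\neq0$, and let $(x_j)$ be any sequence approximating $\gamma$. Then for all large $j$, the configuration $x_j$ agrees on $P_0$ with a reduction.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $P$ from Lemma \ref{lem:finite}, with $|P|\geq5$. Glue one copy of the gadget of Proposition \ref{prop:harmonic} for each ordered harmonic quadruple in $P$ and each further point $w\in P$. Call the result $(S,\cF)$.

If a reduction takes at least three values on a harmonic quadruple, then the symmetries of the quadruple let us assume that its first three entries have distinct values. So its image is harmonic. Part (1) now follows from Proposition \ref{prop:harmonic}(2) and Lemma \ref{lem:glue}.

For (2), let $\iota$ be the realization given by $(x_j)$ and any nonprincipal ultrafilter. Since $P_0$ contains a moving quadruple, $\iota(P)$ does not lie on a circle. Let $(z_1,z_2;z_3,z_4)$ be a harmonic quadruple in $P$ whose first three entries have distinct values. Choose $w\in P$ with $\iota(w)$ off the circle through these values. Then $\{z_1,z_2,z_3,w\}$ is moving. By Proposition \ref{prop:harmonic}(1), we have $w\neq z_4$, and the image of $(z_1,z_2;z_3,z_4)$ is harmonic.

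So $\iota|_P$ is harmonic. This is a finite Boolean combination of polynomial conditions, and the ultrafilter was arbitrary. Hence $x_j|_P$ is harmonic for all large $j$. It also takes at least four values on $P_0$ for large $j$, so Lemma \ref{lem:finite} applies.
\end{proof}

\section{Curves and surfaces}\label{sec:apps}

We now apply Theorem \ref{thm:face} to fields of transcendence degree one and two.

\subsection{Curves of large genus}

We first prove Theorem \ref{thm:genus}, whose statement we recall.

\begin{genusAgain}
Let $G\geq0$. For all sufficiently large $n$, the closed convex cone generated by the curves of geometric genus at most $G$ is a proper subcone of $\NE(\Mbar_{0,n})$.
\end{genusAgain}

\begin{proof}
Let $K=\QQ(y,z)$ be the function field of a smooth plane curve $Z$ over $\QQ$ of genus greater than $G$. Apply Theorem \ref{thm:face} to $P_0=\{\infty,0,1,y,z\}$. An embedding $K\to\Omega$ with $y\mapsto t$ is a reduction with nonzero class on $P_0$. So $\cF$ contains an extremal class $\gamma$ with $\gamma|_{P_0}\neq0$.

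Suppose the curves of geometric genus at most $G$ generate $N(S)$ as a closed cone. By Lemma \ref{lem:generate}, $\gamma$ is then approximated by configurations $x_j$ with values in $\PP^1(k(B_j))$, where $B_j$ has genus at most $G$. For large $j$, the restriction $x_j|_{P_0}$ has nonzero class and agrees with a reduction $\mu\circ\varphi\circ\nu$.

The finite values of $\varphi$ do not all lie in $k$, since the class is nonzero. A proper valuation ring of $K$ containing $\QQ$ has residue field algebraic over $\QQ$. So $\varphi$ is a field embedding whose image is not contained in $k$. Then $\varphi(y)$ and $\varphi(z)$ are cross-ratios of values of $x_j$, and so $\varphi(K)\subseteq k(B_j)$. This gives a nonconstant map $B_j\to Z_k$, which contradicts the Riemann--Hurwitz formula.

This proves the theorem for $n=|S|$. Forgetful maps are surjective on Mori cones and do not increase the geometric genus of a curve, so it holds for all larger $n$.
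\end{proof}

\subsection{Mori cones of surfaces}

\begin{theorem}\label{thm:surface}
Let $X$ be a smooth projective surface over $\overline\QQ$. Then $\NE(X)$ is a shadow of $\NE(\Mbar_{0,n})$ for all sufficiently large $n$.
\end{theorem}

We first set up the labels and the linear map. Choose a model $X_0$ of $X$ over a number field, with very ample line bundles $H_1,\dots,H_r$ on $X_0$ that form a basis of $N^1(X)_\RR$. Let $K$ be the function field of $X_0$. Nefness of a combination of the $H_i$ can be tested on curves in $X_0$, and is unaffected by extending the ground field along any embedding. So we identify $\NE(X)$ with the Mori cone of every base change of $X_0$ to $k$. In this way each morphism $\xi:\operatorname{Spec}\Omega\to X_0$ has a class $[\xi]\in\NE(X)$.

Put $A=2(H_1+\cdots+H_r)$. The bundles $A-H_i$ are very ample, form a basis, and have sum $(r-\frac12)A$. Let $\eta_1,\dots,\eta_r\in N_1(X)_\RR$ be the dual basis. Choose a class $\beta$ far enough inside $\NE(X)$ that $\delta_i=\eta_i+\beta$ lies in $\NE(X)$ for all $i$. Every $\theta\in N_1(X)_\RR$ satisfies
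\begin{equation}\label{eq:identity}
\theta=\sum_{i=1}^r\bigl((A-H_i)\cdot\theta\bigr)\delta_i-\left(r-\tfrac12\right)(A\cdot\theta)\,\beta.
\end{equation}
Since $X$ is a surface, the ample class $H_i$ lies in the interior of $\NE(X)$. So we may choose a positive integer $m$ with
\begin{equation}\label{eq:room}
H_i-\frac1m\bigl((A-H_i)\cdot H_i\bigr)\delta_i\in\NE(X)\qquad\text{for all }i.
\end{equation}

By Bertini's theorem, there are distinct smooth, geometrically irreducible curves $C_{il}\in|H_i|$ on $X_0$, for $1\leq i\leq r$ and $1\leq l\leq m$. Fix a basis of $H^0(X_0,A)$ and an element $s_0$ of it. Let $T\subset K$ consist of $0$ and the ratios $s/s_0$ for $s$ in this basis. Let $T_{il}\subset K$ consist of $0$ and the ratios $s/s_0$, where $s$ runs over a basis of the sections of $A$ that vanish on $C_{il}$. Put
$$P_0=\{\infty\}\cup T\cup\bigcup_{i,l}T_{il},\qquad
\Phi(\gamma)=\frac1m\sum_{i,l}\psi_{T_{il}}(\gamma)\,\delta_i-\left(r-\tfrac12\right)\psi_T(\gamma)\,\beta.$$
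The map $\Phi$ is linear, is defined on $N(S)$ for any $S\supseteq P_0$, and depends only on $\gamma|_{P_0}$.

Since $X_0$ is proper over $\QQ$, a place $\varphi$ from $K$ to $\Omega$ has a \textbf{center} $\xi:\operatorname{Spec}\Omega\to X_0$. We write $v$ for the valuation of $\varphi$, and $v(T)$ for its minimum on $T$, and similarly for $T_{il}$.

\begin{lemma}\label{lem:Phi}
Every reduction $x$ satisfies $\Phi([x|_{P_0}])\in\NE(X)$. Moreover, suppose $x(y)=\varphi(y/\rho)$, where $v(\rho)=v(T)$ and the center $\xi$ lies on none of the curves $C_{il}$. Then $\Phi([x|_{P_0}])=[\xi]$.
\end{lemma}

\begin{proof}
Write $x=\mu\circ\varphi\circ\nu$, and let $\cV$ be the valuation ring of $\varphi$. If $x(0)=x(\infty)$, then all terms of $\Phi$ vanish by Lemma \ref{lem:psi}. Otherwise an element of $\PGL_2(\cV)$ moves $\nu(0),\nu(\infty)$ to $0,\infty$. So up to a M\"obius map of the target, we have $x(y)=\varphi(y/\rho)$ for some $\rho\in K^\times$.

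We evaluate the terms of $\Phi$ on $[x|_{P_0}]$ using Lemma \ref{lem:psi}. If $v(\rho)\neq v(T)$, then $\psi_T=0$. If $v(\rho)=v(T)$, then $\psi_T$ is the height of the image of $\xi$ under $|A|$, which is $A\cdot[\xi]$. In the same way, $\psi_{T_{il}}$ equals $(A-H_i)\cdot[\xi]$ if $v(\rho)=v(T_{il})$, and is zero otherwise. The systems $|A|$ and $|A-H_i|$ have no base points. Hence $v(T_{il})\geq v(T)$, with strict inequality exactly when $\xi$ lies on $C_{il}$.

We may assume $[\xi]\neq0$, so that $\xi$ lies on at most one $C_{il}$. Unless all terms vanish, one of the following holds.

\textbf{Case 1:} The center lies on no $C_{il}$, and $v(\rho)=v(T)$. Then $\Phi=[\xi]$ by \eqref{eq:identity}.

\textbf{Case 2:} The center lies on $C_{il}$, and $v(\rho)=v(T)$. Exactly one term is missing, and
$$\Phi=[\xi]-\frac1m\bigl((A-H_i)\cdot[\xi]\bigr)\delta_i.$$
Since $[\xi]$ is a positive multiple of $H_i$, this lies in $\NE(X)$ by \eqref{eq:room}.

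\textbf{Case 3:} The center lies on $C_{il}$, and $v(\rho)=v(T_{il})$. Then $\Phi$ is a positive multiple of $\delta_i$, which lies in $\NE(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Apply Theorem \ref{thm:face} to $P_0$. We show that $\Phi(\cF)=\NE(X)$. This proves the theorem for $n=|S|$, and hence for all larger $n$.

Let $\gamma\in\cF$ be extremal. If $\gamma|_{P_0}=0$, then $\Phi(\gamma)=0$. Otherwise, Theorem \ref{thm:face}(2) and Lemma \ref{lem:Phi} express $\Phi(\gamma)$ as a limit of classes in $\NE(X)$. Thus $\Phi(\cF)\subseteq\NE(X)$.

Conversely, let $C\subset X_0$ be an integral curve other than the $C_{il}$. Embed its function field in $\Omega$ with image not contained in $k$. The local ring of $X_0$ along $C$ then gives a place $\varphi$ whose center $\xi$ has class a positive multiple of $[C]$. By Theorem \ref{thm:face}(1) and Lemma \ref{lem:Phi}, there is a class $\gamma_C\in\cF$ with $\Phi(\gamma_C)=[\xi]$.

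We can choose these classes so that
\begin{equation}\label{eq:bound}
\|\gamma_C\|\leq c'\,A\cdot\Phi(\gamma_C)
\end{equation}
for a single constant $c'$. To see this, write each element of $P\setminus\{\infty\}$ as a ratio of two sections of a fixed multiple of $A$. For all but finitely many $C$, neither $s_0$ nor any of these denominators vanishes on $C$. For such $C$ we can take $\rho=1$, and $h(\varphi|_P)$ is at most a fixed multiple of $A\cdot[\xi]$. So Theorem \ref{thm:face}(1) gives \eqref{eq:bound}. We enlarge $c'$ to cover the finitely many remaining curves.

Each $C_{il}$ moves in a linear system, so the classes $\Phi(\gamma_C)$ generate a dense subcone of $\NE(X)$. By \eqref{eq:bound}, a convergent sequence in this subcone is the image of a bounded sequence in $\cF$. As $\cF$ is closed, we conclude that $\Phi(\cF)=\NE(X)$.
\end{proof}

\section{The case $g>0$}\label{sec:positive}

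Attaching a fixed one-pointed curve of arithmetic genus one at each of $g$ marked points defines the \textbf{flag map} $\Mbar_{0,g+n}/S_g\to\Mbar_{g,n}$. We use the following result of Gibney, Keel, and Morrison.

\begin{proposition}[From {\cite[Theorem 0.3 and Section 4]{GKM}}]\label{prop:GKM}
Pushforward along the flag map identifies $\NE(\Mbar_{0,g+n}/S_g)$ with a face of $\NE(\Mbar_{g,n})$.
\end{proposition}

When $n$ is small, we must recover labels from unlabeled points. Fedorchuk and Mellit \cite{FM} encode labels by residues modulo distinct primes in order to extend divisors that are nonnegative on F-curves. We adapt their encoding to the full Mori cone.

\begin{proposition}\label{prop:symmetric}
For each $n\geq4$, the cone $\NE(\Mbar_{0,n})$ is a shadow of $\NE(\Mbar_{0,g}/S_g)$ for all sufficiently large $g$.
\end{proposition}

\begin{proof}
We define a face $\cG$ of $\NE(\Mbar_{0,g})$ by $S_g$-invariant linear equations, and an $S_g$-invariant linear map $\Theta$ with $\Theta(\cG)=\NE(\Mbar_{0,n})$. Both then descend to the quotient.

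\textbf{Step 1: A distinguished fiber.} Consider Kapranov's morphism \cite{Kap} from $\Mbar_{0,g}$ to the GIT quotient of $(\PP^1)^g$ with equal weights. It sends a stable curve to its projection onto any component for which the projection is semistable. Let $\cG_0$ be the face on which the pullback of an invariant ample class vanishes. This is the closed cone generated by the contracted curves, by the relative Kleiman criterion (see \cite{DJV}).

Call a configuration \emph{lopsided} if it has a fiber of size at least $g/2$. Lopsided configurations are contracted. Any other configuration is GIT stable, and so is contracted only if its class is zero. By Lemma \ref{lem:generate}, $\cG_0$ is the closed cone generated by the lopsided configurations.

Let $x$ be lopsided with at least three values. Let $W$ be its set of fibers, and let $*\in W$ be the large fiber. We view $x$ also as an injective configuration on $W$. Assign the weights $w(a)=|a|$ for $a\neq*$ and $w(*)=|*|-g$, which sum to zero. For an even function $F:\ZZ\to\RR$ with $F(0)=0$, let $D[F]$ be the invariant divisor given by the function $I\mapsto F(\min(|I|,g-|I|))$. By Section \ref{sec:moduli}, its degree on $[x]$ is computed on $\Mbar_{0,W}$ by the function
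$$J\mapsto F\Bigl(\sum_{a\in J}w(a)\Bigr).$$

\textbf{Step 2: The face and the map.} Choose distinct primes $p_1,\dots,p_{n-1}$, and put
$$\supp(u)=\{i:p_i\nmid u\},\qquad W_i=\{a\in W:p_i\nmid w(a)\}.$$
For $i\neq j$, let $F_{ij}(u)$ be $0$ if $p_ip_j\mid u$ and $1$ otherwise. The resulting divisor on $\Mbar_{0,W}$ is zero if $|W_i\cup W_j|\leq3$. Otherwise it is the pullback from $\Mbar_{0,W_i\cup W_j}$ of $\kappa$ plus an effective sum of boundary divisors. Since $x$ is injective on $W$, we get
\begin{equation}\label{eq:kappa}
D[F_{ij}]\cdot[x]\geq\kappa\cdot[x|_{W_i\cup W_j}]\geq0.
\end{equation}
So the common zero set $\cG$ of the divisors $D[F_{ij}]$ in $\cG_0$ is a face.

A function $f$ on subsets of $\{1,\dots,n-1\}$ with $f(\emptyset)=0$ extends by complementation to subsets of $\{1,\dots,n\}$, and defines a divisor $D_f$ on $\Mbar_{0,n}$. Choose, linearly, one such $f$ for each divisor class. Define $\Theta$ by requiring, for these $f$,
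$$D_f\cdot\Theta(\gamma)=D[f\circ\supp]\cdot\gamma.$$

\textbf{Step 3: $\Theta(\cG)\subseteq\NE(\Mbar_{0,n})$.} Let $\gamma\in\cG$ be extremal. Approximate it by lopsided configurations that all have the same set of fibers $W$, and let $\iota$ be a realization, viewed as an injective map on $W$. Since $\kappa$ is ample, \eqref{eq:kappa} shows that each $\iota(W_i\cup W_j)$ lies on a circle.

Put $W'=\bigcup_iW_i$. The divisors defining $\Theta$ are pulled back from $\Mbar_{0,W'}$. So if $\iota(W')$ lies on a circle, then $\Theta(\gamma)=0$. Assume that it does not. Then no $W_i$ has three or more elements, since three points determine a circle. As the weights sum to zero, each nonempty $W_i$ is a pair.

We claim that any two of these pairs meet. Otherwise we may assume that two of them have images $\{0,\infty\}$ and $\{1,c\}$, with $c\in L_0\setminus\{0,1\}$. Some other pair has image $\{y,z\}$ with $y\notin\PP^1(L_0)$. If $z\in\PP^1(L_0)$, then $z$ and one of the first two pairs give three distinct points of $\PP^1(L_0)$ that lie on a circle with $y$, which is impossible. So $z=c'y$ with $c'\in L_0\setminus\{0,1\}$, and the cross-ratio
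$$\frac{(1-y)(c-c'y)}{(1-c'y)(c-y)}$$
lies in $L_0$. This is a nonconstant rational function of $y$ over the algebraically closed field $L_0$. Hence $y\in L_0$, a contradiction.

Since $|W'|\geq4$, the pairs do not form a triangle, so they have a common element $o$. Let $x$ be one of the approximating configurations. Define a configuration $x'$ on $\{1,\dots,n\}$ by setting $x'(i)=x(a)$ if $W_i=\{o,a\}$, and $x'(i)=x(o)$ if $W_i=\emptyset$ or $i=n$. For $J\subseteq W'\setminus\{o\}$, we have
$$\supp\Bigl(\sum_{a\in J}w(a)\Bigr)=\{i:x'(i)\in x(J)\}.$$
The pullback rules give $\Theta([x])=[x']$. Passing to the limit, we get $\Theta(\gamma)\in\NE(\Mbar_{0,n})$.

\textbf{Step 4: Surjectivity.} Choose positive integers $w_1,\dots,w_{n-1}$ with $\supp(w_i)=\{i\}$, and assume $g\geq2\sum w_i$. Map $\Mbar_{0,n}$ to $\Mbar_{0,g}$ by replacing the $i$th marked point with a fixed tail carrying $w_i$ labels for each $i<n$, and the $n$th with a fixed tail carrying the remaining labels. This takes configurations to lopsided configurations with $|W_i\cup W_j|\leq3$ for all $i,j$. So it sends $\NE(\Mbar_{0,n})$ into $\cG$. The pullback of $D[f\circ\supp]$ is $D_f$, so $\Theta$ is a left inverse to the pushforward.
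\end{proof}

We can now complete the proof of our second main result.

\begin{univAgain}
Let $X$ be a smooth projective surface over $\overline{\QQ}$. Then $\NE(X)$ is a shadow of $\NE(\Mbar_{g,n})$ for all but finitely many $(g,n)$.
\end{univAgain}

\begin{proof}
By Theorem \ref{thm:surface} and Proposition \ref{prop:symmetric}, there are $n_0$ and $g_0$ such that $\NE(X)$ is a shadow of $\NE(\Mbar_{0,n})$ for $n\geq n_0$, and of $\NE(\Mbar_{0,g}/S_g)$ for $g\geq g_0$. The space $\Mbar_{0,g+n}/S_g$ surjects onto the first of these spaces when $n\geq n_0$, and onto the second when $g\geq g_0$. The result follows from Proposition \ref{prop:GKM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:semialg}]
Let $X$ be the blow-up of $\PP^2$ at the nine base points of a general pencil of cubics over $\overline\QQ$. It has infinitely many $(-1)$-curves, each of which is extremal \cite[Chapter 1]{KoM}. Together with the cone theorem, this shows that the set of extremal classes $\theta\in\NE(X)$ with $K_X\cdot\theta=-1$ is countably infinite. A semialgebraic set is finite or uncountable. By the Tarski--Seidenberg theorem, $\NE(X)$ is therefore not semialgebraic. The same theorem shows that shadows and duals of semialgebraic cones are semialgebraic. So the first claim follows from Theorem \ref{thm:univ}.

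Now let $X$ be the product of an elliptic curve over $\overline\QQ$ with itself. Then $\NE(X)$ is a circular cone of dimension at least three \cite[Chapter 1]{KoM}, so it has uncountably many extremal rays. Every extremal ray of a shadow is the image of an extremal ray, and the second claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale1} V.~Alexeev, \emph{The F-conjecture is false}, arXiv:2612.44920.

\bibitem{Ale2} V.~Alexeev, \emph{Counterexamples to the F-conjecture in positive characteristic}, arXiv:2612.44928.

\bibitem{CLTU} A.-M.~Castravet, A.~Laface, J.~Tevelev, and L.~Ugaglia, \emph{Blown-up toric surfaces with non-polyhedral effective cone}, J. Reine Angew. Math. \textbf{800} (2023).

\bibitem{CT} A.-M.~Castravet and J.~Tevelev, \emph{$\Mbar_{0,n}$ is not a Mori dream space}, Duke Math. J. \textbf{164} (2015).

\bibitem{DJV} O.~Debarre, Z.~Jiang, and C.~Voisin, \emph{Pseudo-effective classes and pushforwards}, Pure Appl. Math. Q. \textbf{9} (2013).

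\bibitem{Fed} M.~Fedorchuk, \emph{Semiampleness criteria for divisors on $\Mbar_{0,n}$}, arXiv:1407.7839.

\bibitem{FM} M.~Fedorchuk and A.~Mellit, \emph{Symmetric and non-symmetric F-conjectures are equivalent}, arXiv:2507.12434.

\bibitem{GKM} A.~Gibney, S.~Keel, and I.~Morrison, \emph{Towards the ample cone of $\Mbar_{g,n}$}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem{Hua} L.-K.~Hua, \emph{On the automorphisms of a sfield}, Proc. Nat. Acad. Sci. U.S.A. \textbf{35} (1949).

\bibitem{Kap} M.~Kapranov, \emph{Chow quotients of Grassmannians. I}, I.~M.~Gel'fand Seminar, Adv. Soviet Math. \textbf{16}, Part 2, Amer. Math. Soc., 1993.

\bibitem{Keel} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. \textbf{330} (1992).

\bibitem{KeM} S.~Keel and J.~McKernan, \emph{Contractible extremal rays on $\Mbar_{0,n}$}, Handbook of Moduli, Vol.~II, International Press, 2013.

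\bibitem{KoM} J.~Koll\'ar and S.~Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.

\bibitem{Mnev} N.~Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. \textbf{1346}, Springer, 1988.

\bibitem{Vakil} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006).

\end{thebibliography}

\end{document}
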